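\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\BR}{\mathbb R}
\newcommand{\BX}{\mathbb X}
\newcommand{\LL}{\mathcal L}
\newcommand{\CA}{\mathcal A}
\newcommand{\DD}{\mathcal D}
\newcommand{\FF}{\mathcal F}
\newcommand{\NN}{\mathcal N}
\newcommand{\MM}{\mathcal M}
\newcommand{\ve}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

\title{A L\'evy-type characterization of diffusions corresponding to divergence form operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\small{\bf Abstract:} Let $X$ be the diffusion generated by a uniformly elliptic divergence form operator with measurable, time-dependent coefficients. We prove that $X$ is characterized among all continuous processes by finitely many martingales of the form $u(t,X_t)-\int g(r,X_r)\,dr$. Their number depends only on the dimension and on the bounds for the coefficients. It follows that $X$ is a locally H\"older function of the unique weak solution of a finite-dimensional It\^o equation with bounded drift. We also show that finitely many solutions of the associated equation determine the diffusion, with nearly Lipschitz stability. The characterization holds for a general class of diffusions on doubling metric spaces, which includes Brownian motion on Sierpi\'nski carpets.}

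\section{Introduction}

We ask how many functionals $u(t,X_t)$ are needed to recognize the diffusion $\BX=\{(X,P_{s,x});(s,x)\in\BR^{1+d}\}$ generated by
\begin{equation}\label{eq1.1}
L_t=\frac12\sum_{i,j=1}^d\partial_i(a_{ij}(t,x)\partial_j)+\sum_{i=1}^d b_i(t,x)\partial_i .
\end{equation}
The coefficients are Borel functions on $\BR^{1+d}$, and we assume only that
\begin{equation}\label{eq1.2}
a=a^*,\qquad \lambda I\le a\le\Lambda I,\qquad |b|\le\Lambda_1
\end{equation}
with $\lambda>0$. We put $\LL=\partial_t+L_t$.

For the Wiener process the answer is L\'evy's theorem: the $d(d+3)/2$ martingales attached to the functions $x_i$ and $x_ix_j$ single it out among continuous processes. The same functions serve for nondegenerate operators in non-divergence form with continuous coefficients \cite{SV}. They do not serve for (\ref{eq1.1}), because $X$ is in general a Dirichlet process and not a semimartingale.

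A calculus adapted to this situation was developed in \cite{LZ,DMS,Roz} and, for time-dependent functionals, by Klimsiak \cite{K}. For $u$ in the parabolic energy space, \cite{K} also characterizes the locally finite semimartingales $u(t,X_t)$ by the condition that $\LL u$ is a Radon measure; see \cite{BC} for general Markov processes. A sufficiently rich infinite family of such semimartingales determines $\BX$, by the usual resolvent argument.

Our main result, Theorem \ref{th.div}, says that finitely many are enough. There are $N=N(d,\lambda,\Lambda,\Lambda_1)$ and bounded continuous functions $u_i,g_i$, $1\le i\le N$, with $\LL u_i=g_i$, such that a continuous process $Y$ with $Y_s=x$ has the law $P_{s,x}$ if and only if
\begin{equation}\label{eq1.3}
u_i(t,Y_t)-\int_s^t g_i(r,Y_r)\,dr,\qquad i=1,\dots,N,
\end{equation}
are local martingales. No Markov property, density estimate or information on the quadratic variation of $Y$ is required.

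The classical way of bringing $X$ within It\^o's calculus is a change of variables in $\BR^d$, as in Zvonkin's method \cite{Z}. It is available in dimension one \cite{BCh}, and for time-independent coefficients in the plane, where harmonic coordinates are injective \cite{AN}. In dimension three harmonic coordinates can fold \cite{BMN}. Moreover, a chart would not by itself give uniqueness: by Nadirashvili's example \cite{N}, even a uniformly elliptic It\^o equation with measurable coefficients may have solutions with different laws. The general representation theory of \cite{CJPS,CJ} describes semimartingale functionals of Markov processes and expresses semimartingale Markov processes by stochastic equations, but does not give uniqueness either. We show that passing to a higher, but finite, dimension removes both difficulties. The process $(u_i(t,X_t))_{i\le N}$ determines $(t,X_t)$ and is the unique weak solution of an It\^o equation in $\BR^N$. To our knowledge neither the characterization (\ref{eq1.3}) nor this representation was known for general measurable coefficients.

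The argument uses little more than H\"older continuity of harmonic functions, so we carry it out on doubling metric spaces. One consequence is that the martingale dimension is finite. For symmetric diffusions this is known, with much better bounds, from the work of Kusuoka \cite{Ku} and Hino \cite{Hi} on self-similar sets and of Eriksson-Bique and Murugan \cite{EM} under sub-Gaussian estimates. Such results make the law an extreme point of the set of solutions of a finite martingale problem. Here we make that set a single point.

A second consequence is analytic. For sufficiently regular coefficients, a finite number of suitable solutions determines an elliptic operator up to natural gauge transformations \cite{BU}. For measurable coefficients, the recovery results \cite{BHT,SO} use a number of solutions that grows polylogarithmically with the accuracy. We show that a fixed number determines the resolvent exactly and stably. Unlike those papers, we do not give a reconstruction algorithm.

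The paper is arranged as follows. Section \ref{sec2} fixes the setting.

In Section \ref{sec3} we show that potentials of regular functions lie, on a ball of radius $r$, within $O(r^\kappa)$ of a linear space whose dimension depends on $\kappa$ but not on the ball. The mechanism is the one behind the finite-dimensionality theorems of Colding and Minicozzi \cite{CM} and Li \cite{Li}, whose trace argument we borrow. Related local approximation spaces appear in \cite{BL}.

In Section \ref{sec4} we replace these infinitely many local spaces by a single one, spanned by finitely many random potentials. It plays the role that polynomials play in Taylor's formula. On each ball we argue as in the randomized range finder of \cite{HMT}. We also construct an embedding by the method of Hunt and Kaloshin \cite{HK}.

In Section \ref{sec5} we prove the characterization, together with an invariance principle that needs no tightness assumption. The embedding bounds the number of steps of size $r$ that a solution can make by a fixed power of $1/r$. We then take $\kappa$ larger than this power.

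Section \ref{sec6} contains the results on the operator (\ref{eq1.1}). Known estimates are gathered in Section \ref{sec7}.

We use the following notation. $B(z,r)$ is an open ball, $\|\cdot\|$ is the supremum norm, and $C_0$ is the space of continuous functions vanishing at infinity. A subset of $C_0$ is total if its linear span is dense. Filtrations satisfy the usual conditions. The value of $C$ may change at each occurrence.

\section{Diffusions on doubling spaces}\label{sec2}

Let $(S,\rho)$ be a metric space whose closed balls are compact. Fix $o\in S$ and write $\br z=1+\rho(o,z)$. Let $(Z,P_z)$ be a time-homogeneous strong Markov process on $S$ with continuous paths, infinite lifetime and a Borel transition function. For a ball $B$ with exit time $\tau_B$, and for $q>0$, put
\[
H_Bu(z)=E_zu(Z_{\tau_B}),\quad G_Bg(z)=E_z\int_0^{\tau_B}g(Z_t)\,dt,\quad
R_qf(z)=E_z\int_0^\infty e^{-qt}f(Z_t)\,dt .
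\]
We abbreviate $R=R_1$. A bounded Borel function $h$ on $S$ is harmonic in $B$ if $h=H_Bh$ on $B$. It is then harmonic in every ball contained in $B$.

We assume that the following conditions hold for some $K,D,\beta>0$ and $\alpha,\gamma\in(0,1]$, which we call the \emph{structure constants}.
\begin{enumerate}
\item[(H1)] There is a Borel measure $m$ on $S$ such that for $z\in S$ and $0<r\le r'$,
\[
0<m(B(z,r'))\le K(r'/r)^Dm(B(z,r))<\infty .
\]
\item[(H2)] If $r\le1$ and $h$ is harmonic in $B=B(z,r)$, then
\[
|h(w)-h(w')|\le K(\rho(w,w')/r)^\alpha\sup_B|h|,\qquad w,w'\in B(z,r/2).
\]
\item[(H3)] $E_w\tau_{B(z,r)}\le Kr^\beta$ and $E_z\rho(z,Z_t)\le Kt^\gamma$ for $z,w\in S$ and $r,t\in(0,1]$.
\end{enumerate}

\begin{example}
After multiplying the metric by a constant if necessary, (H1)--(H3) hold in the following cases.

(a) The space-time process of $\BX$, and $\BX$ itself if $a,b$ do not depend on $t$. See Section \ref{sec7}.

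(b) Brownian motion on a Sierpi\'nski carpet, by the Harnack inequality and the exit time and heat kernel estimates of \cite{BB}.

(c) Any strong Markov family of solutions of $dX=\sigma(X)\,dW$ with bounded, uniformly nondegenerate Borel $\sigma$, by \cite{KS}.
\end{example}

For $n\ge1$ let $\NN_n$ be a maximal $2^{-n}$-separated subset of $S$. The balls $B(y,2^{-n})$, $y\in\NN_n$, cover $S$. By (H1), at most $C2^{(n+l)D}$ points $y\in\NN_n$ satisfy $\br y\le2^l$. Hence
\begin{equation}\label{eq.sum}
\sum_{n\ge1}\sum_{y\in\NN_n}(2^n\br y)^{-p}<\infty\qquad\text{for }p>D .
\end{equation}
If $f$ is bounded and Borel, $u=Rf$ and $B$ has radius $r\le1$, then Dynkin's formula and (H3) give
\begin{equation}\label{eq.dyn}
u=H_Bu-G_B(u-f)\ \text{ on }B,\qquad \|G_Bg\|\le Kr^\beta\sup_B|g| .
\end{equation}
We also use the resolvent equation in the form
\begin{equation}\label{eq.res}
R_q\varphi=R\big(\varphi-(q-1)R_q\varphi\big).
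\end{equation}

\begin{lemma}\label{lem.res}
Put $\alpha_0=(\alpha\wedge\beta)/2$ and let $q\ge1$.
\begin{enumerate}
\item[\rm(i)] $|Rf(z)-Rf(z')|\le C\|f\|\rho(z,z')^{\alpha_0}$ for bounded Borel $f$.
\item[\rm(ii)] $\|qR_q\varphi-\varphi\|\le Cq^{-\gamma}\,\mathrm{Lip}(\varphi)$ for bounded Lipschitz $\varphi$.
\item[\rm(iii)] $R_qC_0\subset RC_0\subset C_0$, and $RC_0$ is dense in $C_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i) we may assume $\rho(z,z')<1/4$. Apply (\ref{eq.dyn}) to $B=B(z,\rho(z,z')^{1/2})$ and estimate $H_Bu$ by (H2).

By (H3) and the Markov property, $E_z\rho(z,Z_t)\le K(t^\gamma+t)$ for all $t$. This gives (ii). It also gives $|R_q\varphi(z)|\le C\|\varphi\|/\rho(z,\mathrm{supp}\,\varphi)$, so $R_q\varphi$ vanishes at infinity when $\varphi$ has compact support. Now (iii) follows from (i), (ii) and (\ref{eq.res}).
\end{proof}

Thus $Z$ is a Feller process. Its generator $\CA$ has domain $\DD=RC_0$, and $\CA R_qf=qR_qf-f$. For $u\in\DD$, or a vector of such functions, and for a c\`adl\`ag process $Y$ in $S$, we write
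\[
M^u_t(Y)=u(Y_t)-u(Y_0)-\int_0^t\CA u(Y_r)\,dr .
\]
The process $M^u(Z)$ is a martingale under every $P_z$.

\section{Finite-dimensional approximation of potentials}\label{sec3}

\begin{lemma}\label{lem.mv}
There is $C_1$, depending only on the structure constants, such that if $r\le1$ and $h$ is harmonic in $B=B(z,r)$, then
\[
\sup_{B(z,r/2)}h^2\le\frac{C_1}{m(B)}\int_Bh^2\,dm .
\]
\end{lemma}
\begin{proof}
Let $A^2=m(B)^{-1}\int_Bh^2\,dm$, $\delta(w)=1-\rho(z,w)/r$ and $M=\sup_B\delta^{D/2}|h|<\infty$. Fix $w\in B$ and write $\delta=\delta(w)$. The ball $B(w,\delta r/2)$ lies in $B$, and $|h|\le(2/\delta)^{D/2}M$ on it.

Let $\eta\le1/4$ and $B'=B(w,\eta\delta r)$. By (H2), $|h-h(w)|\le C\eta^\alpha\delta^{-D/2}M$ on $B'$. By (H1), $m(B)\le C(\eta\delta)^{-D}m(B')$. Averaging over $B'$ we get
\[
\delta^{D/2}|h(w)|\le C\eta^{-D/2}A+C\eta^\alpha M .
\]
Choose $\eta$ with $C\eta^\alpha\le1/2$ and take the supremum over $w$. Then $M\le CA$.
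\end{proof}

\begin{proposition}\label{prop.width}
For every $\kappa>0$ there are $k$ and $C$, depending only on $\kappa$ and the structure constants, with the following property. For $z\in S$ and $0<r\le r'\le1$ there is a linear space $V$ of bounded Borel functions on $B(z,r)$ such that $\dim V\le k$ and
\[
\inf_{v\in V}\sup_{B(z,r)}|h-v|\le C(r/r')^\kappa\|h\|
\]
for all $h$ harmonic in $B(z,r')$.
\end{proposition}
\begin{proof}
If $r>r'/4$, take $V=\{0\}$. Otherwise choose $J\ge1$ with $2^{-J-2}r'<r\le2^{-J-1}r'$, and put $B_j=B(z,2^{-j}r')$. Let $\mathcal H_j$ be the closure in $L^2(B_j,m/m(B_j))$ of the space of functions harmonic in $B_0$.

By Lemma \ref{lem.mv}, restriction extends to a bounded map from $\mathcal H_j$ to the bounded Borel functions on $B_{j+1}$. Evaluation at a point of $B_{j+1}$ is a functional on $\mathcal H_j$ of norm at most $C_1^{1/2}$. Hence an orthonormal basis $(e_i)$ of $\mathcal H_j$ satisfies $\sum_ie_i^2\le C_1$ on $B_{j+1}$. After integration, this says that the restriction operator $\Gamma_j:\mathcal H_j\to\mathcal H_{j+1}$ has squared Hilbert--Schmidt norm at most $C_1$.

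Denote singular values by $s_1\ge s_2\ge\dots$. The inequality of arithmetic and geometric means gives
\[
\|\wedge^k\Gamma_j\|=s_1(\Gamma_j)\cdots s_k(\Gamma_j)\le(C_1/k)^{k/2}.
\]
Exterior powers are multiplicative. Therefore $\Gamma=\Gamma_{J-1}\cdots\Gamma_0$ satisfies
\[
s_k(\Gamma)\le\|\wedge^k\Gamma\|^{1/k}\le(C_1/k)^{J/2}.
\]
Fix $k\ge4^\kappa C_1$. Then $\Gamma$ is within $2^{-J\kappa}$, in operator norm, of an operator of rank less than $k$. Let $V$ be the range of that operator, restricted to $B(z,r)\subset B_{J+1}$. One more application of Lemma \ref{lem.mv} bounds the error by $C_1^{1/2}2^{-J\kappa}\|h\|$.
\end{proof}

\begin{definition}
A uniformly bounded family $\FF$ of Borel functions on $S$ has \emph{order} $\kappa\ge0$ and \emph{rank} $k$ if there is a constant $C$ with the following property. For every ball $B$ of radius $r\le1$ there is a linear space $V$ of bounded Borel functions on $B$ such that $\dim V\le k$ and
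\[
\inf_{v\in V}\sup_B|f-v|\le Cr^\kappa,\qquad f\in\FF .
\]
The same definition applies to vector-valued functions.
\end{definition}

Every bounded family has order $0$ and rank $0$. A family of order $\kappa$ also has every smaller order.

\begin{proposition}\label{prop.order}
If $\FF\subset C_0$ has order $\kappa$ and rank $k$, then $R\FF$ has order $\kappa+\beta/2$. Its rank is bounded in terms of $\kappa$, $k$ and the structure constants.
\end{proposition}
\begin{proof}
Suppose that $R\FF$ has order $\kappa'\le\kappa$. We show that it has order $\kappa'+\beta/2$, with controlled rank. Starting from $\kappa'=0$, finitely many such steps prove the proposition.

The family $\{Rf-f:f\in\FF\}$ has order $\kappa'$. Put $\vartheta=(\kappa'+\beta/2)/(\kappa'+\beta)\in(0,1)$. Given $B=B(z,r)$ with $r\le1$, let $B'=B(z,r^\vartheta)$. On $B'$ write $Rf-f=v+e$, where $v$ belongs to a space $V'$ of bounded dimension which does not depend on $f$, and $|e|\le Cr^{\vartheta\kappa'}$. By (\ref{eq.dyn}),
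\[
Rf=H_{B'}Rf-G_{B'}v-G_{B'}e\qquad\text{on }B .
\]
The last term is at most $Cr^{\vartheta(\kappa'+\beta)}=Cr^{\kappa'+\beta/2}$ in absolute value. The middle term lies in $G_{B'}V'$. The first term is harmonic in $B'$ and bounded uniformly in $f$. By Proposition \ref{prop.width} with the exponent $(\kappa'+\beta/2)/(1-\vartheta)$, it lies on $B$ within $Cr^{\kappa'+\beta/2}$ of a fixed space of bounded dimension.
\end{proof}

\begin{corollary}\label{cor.total}
For every $\kappa$ there is a total sequence $(f_j)\subset C_0$ of order $\kappa$ whose rank depends only on $\kappa$ and the structure constants.
\end{corollary}
\begin{proof}
Let $(\psi_j)$ be dense in the unit ball of $C_0$. Put $f_j=R^l\psi_j$, where $R^l$ is the $l$-th power of $R$ and $l\beta/2\ge\kappa$. The sequence is total because $R$ is bounded and has dense range. Its order is given by Proposition \ref{prop.order}.
\end{proof}

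\section{Potentials of random functions}\label{sec4}

In this section the $\xi$'s are independent standard normal variables on an auxiliary probability space. They serve only to select the test functions.

\begin{proposition}\label{prop.span}
Let $(f_j)\subset C_0$ have order $\kappa$ and rank $k_0$, and let $w_j>0$, $\sum_jw_j<\infty$. There is $N$, depending only on $\kappa$, $k_0$ and the structure constants, such that the functions
\[
f^i=\sum_jw_j\xi_{ij}f_j,\qquad i=1,\dots,N,
\]
almost surely have the following property, with some finite random constant $C$. If $f=\sum_jw_j\eta_jf_j$ with $\sum_j\eta_j^2\le1$, and if $z\in S$ and $0<r\le1/2$, then there is $c\in\BR^N$ such that $|c|\le C\br z/r$ and
\begin{equation}\label{eq.span}
\Big|f-\sum_ic_if^i\Big|+\Big|Rf-\sum_ic_iRf^i\Big|\le C\br z\,r^{\kappa-1}\qquad\text{on }B(z,r).
\end{equation}
\end{proposition}
\begin{proof}
By Proposition \ref{prop.order}, the family of pairs $(f_j,Rf_j)$ has order $\kappa$ and a controlled rank $k$. Take $N\ge k+D$. Almost surely $\sum_{i,j}w_j|\xi_{ij}|<\infty$, so the series defining $f^i$ converge in $C_0$.

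Fix $n\ge1$ and $y\in\NN_n$. On $B=B(y,2^{1-n})$ write
\[
(f_j,Rf_j)=v_j+e_j,\qquad v_j\in V,\quad \dim V\le k,\quad \sup_B|e_j|\le C2^{-n\kappa}.
\]
The formula $\Theta\eta=\sum_jw_j\eta_jv_j$ defines a bounded map $\Theta:\ell^2\to V$. Let $\omega_1,\dots,\omega_{k'}$, $k'\le k$, be an orthonormal basis of $(\ker\Theta)^\perp$. If $k'=0$, the choice $c=0$ will do on $B$, so assume $k'\ge1$. The $k'\times N$ matrix $G=G^{n,y}$ with entries $G_{li}=\sum_j\omega_{lj}\xi_{ij}$ has independent standard normal entries. Since $w_jv_j=\sum_l\omega_{lj}\Theta\omega_l$, almost surely
\begin{equation}\label{eq.G}
\sum_jw_j\xi_{ij}v_j=\sum_lG_{li}\,\Theta\omega_l,\qquad i=1,\dots,N .
\end{equation}

Let $s(G)$ be the least singular value of $G$. By Lemma \ref{lem.gauss}, the probability that $s(G^{n,y})<(2^n\br y)^{-1}$ is at most $C(2^n\br y)^{-D-1}$. By (\ref{eq.sum}) and the Borel--Cantelli lemma, almost surely only finitely many of these events occur. All the numbers $s(G^{n,y})$ are almost surely positive. Hence, with a finite random $C$,
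\[
s(G^{n,y})^{-1}\le C2^n\br y\qquad\text{for all }n,y .
\]

Given $\eta$, let $c$ be the solution of least norm of the system $(Gc)_l=\sum_j\omega_{lj}\eta_j$, $l\le k'$. Then $|c|\le C2^n\br y$. By (\ref{eq.G}), $\sum_ic_i\sum_jw_j\xi_{ij}v_j=\Theta\eta$. Consequently, on $B$,
\[
(f,Rf)-\sum_ic_i(f^i,Rf^i)=\sum_jw_j\Big(\eta_j-\sum_ic_i\xi_{ij}\Big)e_j ,
\]
and the right-hand side is bounded by $C(1+|c|)2^{-n\kappa}$. Finally, given $z$ and $r$, choose $n$ with $2^{-n-1}<r\le2^{-n}$ and $y\in\NN_n$ with $\rho(y,z)<2^{-n}$. Then $B(z,r)\subset B$ and $\br y\le2\br z$.
\end{proof}

The point of Proposition \ref{prop.span} is that the same $N$ functions work on all balls. We next construct an embedding whose exponent is fixed once and for all.

\begin{proposition}\label{prop.emb}
There are $N_1$ and $\theta$, depending only on the structure constants, and $\Psi\in\DD^{N_1}$ such that for every compact $F\subset S$ and some $c_F>0$,
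\begin{equation}\label{eq.emb}
|\Psi(z)-\Psi(z')|\ge c_F\,\rho(z,z')^\theta,\qquad z,z'\in F .
\end{equation}
\end{proposition}
\begin{proof}
Put $\varphi_y=(1-\rho(y,\cdot))^+$. By Lemma \ref{lem.res}(ii) we can choose $q_n=C2^{n/\gamma}\ge1$ so that $\|q_nR_{q_n}\varphi_y-\varphi_y\|\le2^{-n}$ for all $y$. By (\ref{eq.res}), the function $u_{n,y}=R_{q_n}\varphi_y$ equals $Rf$ for some $f\in C_0$ with $\|f\|\le1$. Define
\[
\Psi^i=\sum_{n\ge1}\sum_{y\in\NN_n}(2^n\br y)^{-D-1}\xi_{i,n,y}\,u_{n,y},\qquad i=1,\dots,N_1 .
\]
By (\ref{eq.sum}), almost surely $\Psi^i\in\DD$. By Lemma \ref{lem.res}(i), $\Psi$ is H\"older continuous with exponent $\alpha_0$.

Let $z\ne z'$ lie in $F$ and put $r=\rho(z,z')\wedge1$. Choose $n$ with $r/16<2^{-n}\le r/8$, and $y\in\NN_n$ with $\rho(y,z)<2^{-n}$. Then $\varphi_y(z)-\varphi_y(z')\ge r-2^{1-n}\ge6\cdot2^{-n}$, whence
\[
u_{n,y}(z)-u_{n,y}(z')\ge4\cdot2^{-n}/q_n .
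\]
Put $\theta_0=D+2+1/\gamma$. The variables $\Psi^i(z)-\Psi^i(z')$ are independent and normal, with standard deviation at least $C^{-1}\rho(z,z')^{\theta_0}$, where $C$ depends on $F$. Therefore
\begin{equation}\label{eq.small}
\mathrm{Prob}\big(|\Psi(z)-\Psi(z')|\le\ve\big)\le C\big(\ve\rho(z,z')^{-\theta_0}\big)^{N_1}.
\end{equation}

For $\ell=2^{-n}$ take a $\delta$-net of $F$ with $\delta=\ell^{3\theta_0/\alpha_0}$ and at most $C\delta^{-D}$ points. Consider the event that two net points at distance at least $\ell/2$ have images at distance at most $2\ell^{2\theta_0}$. By (\ref{eq.small}), its probability is at most $C\ell^{\theta_0(N_1-6D/\alpha_0)}$. This is summable in $n$ if we fix $N_1>6D/\alpha_0$.

Moving a point to the net changes $\Psi$ by $O(\ell^{3\theta_0})$. Hence almost surely, for all large $n$ and all $z,z'\in F$,
\[
\rho(z,z')\ge2^{-n}\quad\Longrightarrow\quad|\Psi(z)-\Psi(z')|\ge2^{-2n\theta_0}.
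\]
This is (\ref{eq.emb}) with $\theta=2\theta_0$. Apply it to the closed balls with centre $o$ and integer radius, and fix a realization that works for all of them.
\end{proof}

\section{The finite martingale problem}\label{sec5}

We now choose the test functions. Take $\Psi$ and $\theta$ from Proposition \ref{prop.emb}, and only then put
\[
\kappa=2\theta+2 .
\]
Let $(f_j)$ be the total sequence of order $\kappa$ from Corollary \ref{cor.total}. Fix functions $f^1,\dots,f^{N_2}$ having the property of Proposition \ref{prop.span} with $w_j=2^{-j}$. Let $\psi\in C_0$ be strictly positive, and set
\begin{equation}\label{eq.Phi}
\Phi=(\Psi,Rf^1,\dots,Rf^{N_2},R\psi)\in\DD^N,\qquad N=N_1+N_2+1 .
\end{equation}
The number $N$ depends only on the structure constants. The map $\Phi$ satisfies (\ref{eq.emb}), never vanishes, and tends to $0$ at infinity. It is therefore a homeomorphism onto its image, and $\Phi(S)\cup\{0\}$ is compact.

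\begin{definition}
Let $F\subset S$ be compact, $T>0$ and $\ve\in(0,1]$. An \emph{$\ve$-solution in $F$ up to time $T$} is a pair $(Y,\sigma)$, where $Y$ is an adapted c\`adl\`ag process and $\sigma\le T$ is a stopping time, such that for some local martingale $M$ with $M_0=0$ and all $t\le\sigma$,
\[
Y_t\in F,\qquad\rho(Y_{t-},Y_t)\le\ve,\qquad|M^\Phi_t(Y)-M_t|\le\ve .
\]
For $u\in\DD$ put
\[
\omega_u(\ve)=\sup_{(Y,\sigma)}\ \inf_{U}\ E\sup_{t\le\sigma}|M^u_t(Y)-U_t| .
\]
Here the supremum is over all such $\ve$-solutions, and the infimum is over square-integrable martingales $U$ with $U_0=0$ in the filtration of the given solution.
\end{definition}

\begin{proposition}\label{prop.key}
For all $F$, $T$ and $u\in\DD$ we have $\omega_u(\ve)\to0$ as $\ve\to0$.
\end{proposition}
\begin{proof}
The map $f\mapsto\omega_{Rf}(\ve)$ is a seminorm on $C_0$, bounded by $(2+2T)\|f\|$ uniformly in $\ve$. Since $(f_j)$ is total, it suffices to consider $u=R(w_jf_j)$. The constants below may depend on $F$, $T$ and $\Phi$.

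Let $\ve$ be small and $\ell=\ve^{1/\kappa}$. Cover $F$ by finitely many balls $B(y,\ell)$ with $y\in F$. By Proposition \ref{prop.span}, for each of them there is $c(y)\in\BR^N$ such that
\begin{equation}\label{eq.loc}
|c(y)|\le C/\ell,\qquad|u-c(y)\cdot\Phi|+|\CA u-c(y)\cdot\CA\Phi|\le C\ell^{\kappa-1}\quad\text{on }B(y,4\ell).
\end{equation}

Let $(Y,\sigma)$ be an $\ve$-solution. The stopped process $M_{\cdot\wedge\sigma}$ is bounded by a constant $C$, so it is a martingale. Define
\[
\tau_0=0,\qquad\tau_{k+1}=\sigma\wedge\inf\{t>\tau_k:\rho(Y_t,Y_{\tau_k})>\ell\}.
\]
Let $\nu$ be the number of indices $k$ with $\tau_k<\sigma$. It is finite because $Y$ is c\`adl\`ag. We write $\Delta_k$ for the increment over $[\tau_k,\tau_{k+1}]$.

\emph{The number of steps.} If $\tau_{k+1}<\sigma$, then $\rho(Y_{\tau_k},Y_{\tau_{k+1}})\ge\ell$. By (\ref{eq.emb}),
\[
c_F\ell^\theta\le|\Delta_k\Phi(Y)|\le|\Delta_kM|+\|\CA\Phi\|(\tau_{k+1}-\tau_k)+2\ve .
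\]
Since $\ve=\ell^\kappa$ and $\kappa>\theta$, we have $2\ve\le c_F\ell^\theta/2$ for small $\ve$. Squaring and summing over $k$ gives
\[
(\nu-1)\ell^{2\theta}\le C\sum_k|\Delta_kM|^2+C .
\]
As $E\sum_k|\Delta_kM|^2=E|M_\sigma|^2\le C$, it follows that
\begin{equation}\label{eq.steps}
E\nu\le C\ell^{-2\theta}.
\end{equation}

\emph{The martingale.} Let $y_k$ be the centre of the first ball of the cover that contains $Y_{\tau_k}$. The jumps of $Y$ are at most $\ve\le\ell$, so $Y$ stays in $B(y_k,4\ell)$ during $[\tau_k,\tau_{k+1}]$. Put
\[
U_t=\sum_kc(y_k)\cdot(M_{t\wedge\tau_{k+1}}-M_{t\wedge\tau_k}).
\]
This is the integral of a bounded predictable process with respect to $M_{\cdot\wedge\sigma}$, hence a square-integrable martingale.

Consider an increment over a subinterval of $[\tau_k,\tau_{k+1}]$. By (\ref{eq.loc}), the increments of $M^u(Y)$ and $c(y_k)\cdot M^\Phi(Y)$ differ by at most $C\ell^{\kappa-1}$. The increments of $c(y_k)\cdot M^\Phi(Y)$ and $c(y_k)\cdot M$ differ by at most $C\ve/\ell=C\ell^{\kappa-1}$. Summing over the steps and using (\ref{eq.steps}), we obtain
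\[
E\sup_{t\le\sigma}|M^u_t(Y)-U_t|\le C\ell^{\kappa-1}E\nu\le C\ell^{\kappa-1-2\theta}=C\ve^{1/\kappa}.\qedhere
\]
\end{proof}

To remove the localization we use the following observation. Fix $z\in S$, $T>0$ and $A\ge1$, and put
\[
\sigma_A=T\wedge\inf\{t:\rho(z,Y_t)>A\},\qquad\chi_A=(1-\rho(z,\cdot)/A)^+,\qquad u_A=R\chi_A .
\]
By Lemma \ref{lem.res}(ii), $\|u_A-\chi_A\|=\|\CA u_A\|\le C/A$. Since $\chi_A(Y_{\sigma_A})=0$ when $\sigma_A<T$, every c\`adl\`ag process $Y$ with a deterministic starting point satisfies
\begin{equation}\label{eq.exit}
P(\sigma_A<T)\le1-\chi_A(Y_0)+\frac{C(2+T)}A+|EM^{u_A}_{\sigma_A}(Y)| .
\end{equation}

\begin{theorem}\label{th.main}
Assume {\rm(H1)--(H3)} and let $\Phi\in\DD^N$ be given by {\rm(\ref{eq.Phi})}. Let $Y$ be a continuous process in $S$, adapted to a filtration $(\mathcal G_t)$, with $Y_0=z$. If $M^\Phi(Y)$ is a local martingale, then $Y$ is a $(\mathcal G_t)$-Markov process with law $P_z$.

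It is enough that $Y$ be defined, and $M^\Phi(Y)$ be a local martingale, up to the time $\zeta$ at which $Y$ leaves every compact set. In that case $\zeta=\infty$ almost surely.
\end{theorem}
\begin{proof}
For every $\ve>0$ the pair $(Y,\sigma_A)$ is an $\ve$-solution in the closed ball with centre $z$ and radius $A$. By Proposition \ref{prop.key}, for each $u\in\DD$ the process $M^u_{\cdot\wedge\sigma_A}(Y)$ is an $L^1$-limit of martingales. Hence it is a martingale.

By (\ref{eq.exit}), $P(\sigma_A<T)\le C(2+T)/A$, so $\zeta=\infty$. Letting $A\to\infty$ and using bounded convergence, we see that $M^u(Y)$ is a martingale for every $u\in\DD$.

Take $u=R_q\varphi$ with $\varphi\in C_0$ and $q\ge1$. Integration by parts gives
\[
E\Big(\int_0^\infty e^{-qt}\varphi(Y_{s+t})\,dt\,\Big|\,\mathcal G_s\Big)=R_q\varphi(Y_s).
\]
By uniqueness of Laplace transforms and continuity in $t$,
\[
E(\varphi(Y_{s+t})\,|\,\mathcal G_s)=E_{Y_s}\varphi(Z_t)
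\]
for all $s,t\ge0$. This is the assertion.
\end{proof}

\begin{corollary}
Under each $P_z$, every local martingale of the natural filtration of $Z$ is a constant plus a stochastic integral with respect to the $N$-dimensional martingale $M^\Phi(Z)$.
\end{corollary}
\begin{proof}
By Theorem \ref{th.main}, $P_z$ is an extreme point of the set of laws on the space of continuous paths under which $M^\Phi$ is a martingale. By the Jacod--Yor theorem \cite{JY}, this is equivalent to the stated representation property.
\end{proof}

The same $N$ functions detect convergence to $Z$. No estimate on the approximating processes is needed beyond the size of their jumps.

\begin{theorem}\label{th.conv}
Let $Y^n$ be adapted c\`adl\`ag processes in $S$ with $Y^n_0=z_n\to z$. Suppose that there are numbers $\ve_n\to0$ and local martingales $M^n$ with $M^n_0=0$ such that
\[
\rho(Y^n_{t-},Y^n_t)\le\ve_n,\qquad|M^\Phi_t(Y^n)-M^n_t|\le\ve_n(1+t),\qquad t\ge0 .
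\]
Then the laws of $Y^n$ converge weakly to $P_z$ in the Skorokhod topology.
\end{theorem}
\begin{proof}
Fix $T$ and $A$, and let $\sigma^n$ be the time $\sigma_A$ for $Y^n$. For large $n$, $(Y^n,\sigma^n)$ is an $\ve_n(1+T)$-solution in the closed ball $F$ with centre $z$ and radius $A+1$. By Proposition \ref{prop.key} and (\ref{eq.exit}),
\begin{equation}\label{eq.cont}
\limsup_nP(\sigma^n<T)\le C(2+T)/A .
\end{equation}

Let $\eta>0$, and take a finite $\eta$-net of $F$. For $y$ in the net put $\varphi_y=(1-\rho(y,\cdot))^+$ and $u_y=qR_q\varphi_y$. Choose $q$ so large that $\|u_y-\varphi_y\|\le\eta$. Then $\|\CA u_y\|\le q\eta$.

Let $\tau\le\tau'\le\sigma^n$ be stopping times with $\tau'-\tau\le\delta$. Let $y$ be the first net point within $\eta$ of $Y^n_\tau$. Then
\begin{align*}
\rho(Y^n_\tau,Y^n_{\tau'})\wedge1&\le\varphi_y(Y^n_\tau)-\varphi_y(Y^n_{\tau'})+2\eta\\
&\le M^{u_y}_\tau(Y^n)-M^{u_y}_{\tau'}(Y^n)+4\eta+q\eta\delta .
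\end{align*}
The point $y$ is known at time $\tau$ and takes finitely many values. By Proposition \ref{prop.key}, the expectation of the right-hand side is at most $4\eta+q\eta\delta+o(1)$, uniformly in $\tau,\tau'$. Together with (\ref{eq.cont}), this gives tightness by Aldous' criterion \cite{Al}.

Every limit $Y$ is continuous and starts at $z$. Let $s<t\le T$, and let $\Xi$ be a bounded continuous functional of the path up to time $s$. Stopping at $\sigma^n$ and using (\ref{eq.cont}), we get
\[
\limsup_n\big|E\,\Xi(Y^n)\big(M^\Phi_t(Y^n)-M^\Phi_s(Y^n)\big)\big|\le C/A
\]
with $C$ independent of $A$. Hence $M^\Phi(Y)$ is a martingale, and Theorem \ref{th.main} identifies the law of $Y$.
\end{proof}

\section{It\^o equations and identification of divergence form operators}\label{sec6}

We return to (\ref{eq1.1}) and (\ref{eq1.2}). Let $S=\BR^{1+d}$ with the parabolic metric, and let $Z_t=(s+t,X_{s+t})$ under $P_{s,x}$. By Proposition \ref{prop.ver}, (H1)--(H3) hold with constants depending only on $d,\lambda,\Lambda,\Lambda_1$, and $\CA u=\LL u$ in the weak sense for $u\in\DD$. If the coefficients do not depend on $t$, we may take $S=\BR^d$ and $Z=X$ instead. Theorem \ref{th.main} now reads as follows.

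\begin{theorem}\label{th.div}
There are $N=N(d,\lambda,\Lambda,\Lambda_1)$ and functions $u_i,g_i\in C_0(\BR^{1+d})$ with $\LL u_i=g_i$, $1\le i\le N$, having the following property. For every $(s,x)$, a continuous process $(Y_t)_{t\ge s}$ in $\BR^d$ with $Y_s=x$ has the law $P_{s,x}$ if and only if the $N$ processes {\rm(\ref{eq1.3})} are local martingales in its natural filtration.

If $a,b$ do not depend on $t$, then $u_i,g_i$ can be chosen in $C_0(\BR^d)$.
\end{theorem}

Here $(u_1,\dots,u_N)=\Phi$. Put $\MM=\Phi(S)$ and $\sigma=a^{1/2}$, and fix a Borel version of the $N\times d$ matrix $\nabla\Phi$ of spatial derivatives. For $y\in\MM$ define
\[
\mathbf b(y)=(\LL\Phi)(\Phi^{-1}(y)),\qquad\Sigma(y)=(\nabla\Phi\,\sigma)(\Phi^{-1}(y)),
\]
and set both equal to zero on $\BR^N\setminus\MM$. These are Borel functions on $\BR^N$, and $\mathbf b$ is bounded. By (\ref{eq.emb}), $\Phi^{-1}$ is locally H\"older continuous on $\MM$.

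\begin{theorem}\label{th.sde}
For every $(s,x)\in\BR^{1+d}$ the It\^o equation
\begin{equation}\label{eq.sde}
dY_t=\mathbf b(Y_t)\,dt+\Sigma(Y_t)\,dW_t,\qquad Y_0=\Phi(s,x),
\end{equation}
where $W$ is a $d$-dimensional Wiener process, has a weak solution which is unique in law. The solution stays in $\MM$, and $\Phi^{-1}(Y)$ has the law of $(s+t,X_{s+t})_{t\ge0}$ under $P_{s,x}$.
\end{theorem}
\begin{proof}
By Proposition \ref{prop.ito}, the process $\Phi(s+t,X_{s+t})$ is a solution.

Let $Y$ be any solution. The coefficients vanish on the complement of the compact set $\MM\cup\{0\}$. Hence $Y$ is constant on every time interval that it spends in this complement. By continuity, it never enters the complement.

Let $\zeta$ be the first time at which $Y=0$. On $[0,\zeta)$ the process $Z'=\Phi^{-1}(Y)$ is continuous. If $\zeta<\infty$, it leaves every compact set as $t\uparrow\zeta$. Moreover, $M^\Phi(Z')=\int_0^\cdot\Sigma(Y)\,dW$ is a local martingale on $[0,\zeta)$. By Theorem \ref{th.main}, $\zeta=\infty$ and $Z'$ has the stated law.
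\end{proof}

\begin{remark}
Even for the Wiener process one needs $N\ge d(d+3)/2$, which is the number in L\'evy's theorem. Indeed, let $u_1,\dots,u_N\in\DD$ with $S=\BR^d$ and $N<d(d+3)/2$. Then $u_i\in W^{2,p}_{loc}$ for all finite $p$. By counting dimensions, there are Borel fields $e$ of symmetric matrices and $v$ of vectors such that
\[
|e|+|v|=\tfrac12,\qquad\tfrac12\mathrm{tr}(e\nabla^2u_i)+v\cdot\nabla u_i=0\quad\text{a.e.},\quad i\le N .
\]
The It\^o equation with covariance $I+e$ and drift $v$ has a weak solution, to which the It\^o--Krylov formula applies \cite[Chapter 2]{Kr}. This solution makes all $N$ test processes martingales, but it is not a Wiener process.

Our value of $N$ is far from this lower bound. We do not know whether $N$ can be taken independent of $\Lambda/\lambda$.
\end{remark}

We end with the identification of the operator. Let $(h_j)$ be the Hermite functions of $S=\BR^{1+d}$, ordered by total degree. If only time-independent operators are considered, one may take $S=\BR^d$. The random functions
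\begin{equation}\label{eq.data}
f^i=\sum_jj^{-p}\xi_{ij}h_j
\end{equation}
do not depend on the coefficients. Recall that $Rf$ is the bounded weak solution of $u-\LL u=f$. We write $R'$ for the resolvent of a second operator $L'_t$.

\begin{theorem}\label{th.id}
For every $\delta\in(0,1)$ there are $N$ and $p$, depending only on $\delta,d,\lambda,\Lambda,\Lambda_1$, such that for each $L_t$ satisfying {\rm(\ref{eq1.2})} the following holds almost surely. For every Schwartz function $f$ there is $C$ such that for all $L'_t$ satisfying {\rm(\ref{eq1.2})} and all $z\in S$,
\begin{equation}\label{eq.stab}
|Rf(z)-R'f(z)|\le C\br z\,\Big(\max_{i\le N}\|Rf^i-R'f^i\|\Big)^{1-\delta}.
\end{equation}
In particular, if $Rf^i=R'f^i$ for $i=1,\dots,N$, then the two diffusions coincide and $a=a'$ almost everywhere.
\end{theorem}
\begin{proof}
Fix an integer $\kappa\ge4/\delta$. The $C^\kappa$-norms of the $h_j$ grow at most polynomially in $j$. Hence, for $p$ large, the functions $f_j=j^{2-p}h_j$ are bounded in $C^\kappa$. By Taylor's formula they form a family of order $\kappa$, whose rank depends only on $\kappa$ and $d$. Apply Proposition \ref{prop.span} with $w_j=j^{-2}$; this gives the functions (\ref{eq.data}). The Hermite coefficients of $f$ decay faster than any power, so a nonzero multiple of $f$ has the form required in that proposition.

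Let $\ve$ denote the maximum in (\ref{eq.stab}), and put $Q=Rf-R'f$. Fix $z\in S$ and a small $r$, and take $c$ from Proposition \ref{prop.span}. Put
\[
\phi=f-\sum_ic_if^i,\qquad v=Rf-\sum_ic_iR'f^i ,
\]
so that $Q=v-R'\phi$. We have
\[
|v|+|\phi|\le C\br z(r^{\kappa-1}+\ve/r)\ \text{ on }B(z,r),\qquad|v|+|\phi|\le C\br z/r\ \text{ on }S .
\]
Let $P'_z$ be the law of the second diffusion and let $h=r^3$. By the Markov property,
\[
Q(z)-e^{-h}E'_zQ(Z_h)=v(z)-e^{-h}E'_zv(Z_h)-E'_z\int_0^he^{-t}\phi(Z_t)\,dt .
\]
By (\ref{eq.ar}), $P'_z(Z_t\notin B(z,r))\le Ce^{-1/(Cr)}\le Cr^\kappa$ for $t\le h$. Therefore
\[
|Q(z)-e^{-h}E'_zQ(Z_h)|\le C\br z(r^{\kappa-1}+\ve/r),\qquad z\in S .
\]
The function $Q$ is bounded, and $E'_z\br{Z_t}\le\br z+C(1+t)$. Iterating the last inequality, we get
\[
|Q(z)|\le C(r^{\kappa-1}+\ve/r)\sum_{k\ge0}e^{-kh}E'_z\br{Z_{kh}}\le C\br z\,r^{-3}(r^{\kappa-1}+\ve/r).
\]
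If $\ve$ is positive and small, take $r=\ve^{1/\kappa}$. This gives the bound $C\br z\ve^{1-4/\kappa}$, and so (\ref{eq.stab}). If $\ve=0$, let $r\to0$. If $\ve$ is bounded away from zero, (\ref{eq.stab}) follows from $|Q|\le2\|f\|$.

When $\ve=0$, density gives $R=R'$ on $C_0$. The two generators then agree, and so do the diffusions. By Proposition \ref{prop.ito}, $X$ has quadratic variation $\int a(t,X_t)\,dt$. Since the transition density is positive, $a=a'$ almost everywhere.
\end{proof}

\section{Appendix}\label{sec7}

We recall the facts about $\BX$ used above; see \cite{Ar,LSU,St}. The family $\BX$ is a conservative strong Markov family with continuous paths. Its transition density $p$ is the weak fundamental solution for $\LL$. It is positive and satisfies
\begin{equation}\label{eq.ar}
p(s,x,t,y)\le C(t-s)^{-d/2}\exp\Big(-\frac{|x-y|^2}{C(t-s)}\Big),\qquad0<t-s\le1 .
\end{equation}
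For bounded $f$, the function $Rf$ is the bounded weak solution of $u-\LL u=f$. Functions harmonic for the space-time process in a cylinder are weak solutions of $\LL h=0$ there. They satisfy the interior H\"older estimate of De Giorgi, Nash and Moser. On cylinders of radius at most one, all constants depend only on $d,\lambda,\Lambda,\Lambda_1$.

\begin{proposition}\label{prop.ver}
The space-time process of $\BX$ satisfies {\rm(H1)--(H3)} for the metric $\rho((s,x),(t,y))=|t-s|^{1/2}\vee|x-y|$. If $a,b$ do not depend on $t$, then $\BX$ satisfies {\rm(H1)--(H3)} for a multiple of the Euclidean metric. In both cases the structure constants depend only on $d,\lambda,\Lambda,\Lambda_1$.
\end{proposition}
\begin{proof}
Lebesgue measure satisfies (H1), with $D=d+2$ and $D=d$ respectively. Condition (H2) is the interior H\"older estimate. The second part of (H3), with $\gamma=1/2$, follows from (\ref{eq.ar}).

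In the space-time case $\tau_{B(z,r)}\le2r^2$. In the time-independent case, (\ref{eq.ar}) gives $A\ge1$ such that $P_w(X_{Ar^2}\in B(x,r))\le1/2$ for all $w,x$ whenever $Ar^2\le1$. By the Markov property, $E_w\tau_{B(x,r)}\le2Ar^2$ for these $r$. It remains to multiply the metric by $A^{1/2}$.
\end{proof}

\begin{proposition}\label{prop.ito}
Under each $P_{s,x}$ the process $X$ has quadratic covariation $\int_s^\cdot a(r,X_r)\,dr$. There is a $d$-dimensional Wiener process $W$ such that for every $u\in\DD$ and $t\ge s$,
\[
u(t,X_t)-u(s,x)=\int_s^t\LL u(r,X_r)\,dr+\int_s^t(\nabla u\,\sigma)(r,X_r)\,dW_r .
\]
\end{proposition}
\begin{proof}
See \cite{Roz} and \cite[Sections 3 and 4]{K}. In \cite{K} the formula is given, for every starting point, on intervals $[s',t]$ with $s'>s$. In our case the stochastic integral over $[s',t]$ is bounded uniformly in $s'$, so It\^o's isometry allows us to let $s'\downarrow s$.
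\end{proof}

\begin{lemma}\label{lem.gauss}
Let $G$ be a $k\times N$ matrix with independent standard normal entries, where $k\le N$. Its least singular value satisfies
\[
\mathrm{Prob}(s(G)<\ve)\le C(k,N)\,\ve^{N-k+1}.
\]
\end{lemma}
\begin{proof}
If $s(G)<\ve$, then some combination of the rows with a unit coefficient vector has norm less than $\ve$. One of the coefficients has modulus at least $k^{-1/2}$, so the corresponding row is within $k^{1/2}\ve$ of the span of the others. Given the other rows, this distance is the norm of a standard normal vector in $\BR^{N-k+1}$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{Al} D. Aldous, Stopping times and tightness, \emph{Ann. Probab.} 6 (1978), 335--340.

\bibitem{AN} G. Alessandrini, V. Nesi, Univalent $\sigma$-harmonic mappings, \emph{Arch. Ration. Mech. Anal.} 158 (2001), 155--171.

\bibitem{Ar} D. G. Aronson, Non-negative solutions of linear parabolic equations, \emph{Ann. Scuola Norm. Sup. Pisa} 22 (1968), 607--694.

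\bibitem{BL} I. Babu\v ska, R. Lipton, Optimal local approximation spaces for generalized finite element methods with application to multiscale problems, \emph{Multiscale Model. Simul.} 9 (2011), 373--406.

\bibitem{BU} G. Bal, G. Uhlmann, Reconstruction of coefficients in scalar second-order elliptic equations from knowledge of their solutions, \emph{Comm. Pure Appl. Math.} 66 (2013), 1629--1652.

\bibitem{BB} M. T. Barlow, R. F. Bass, Brownian motion and harmonic analysis on Sierpinski carpets, \emph{Canad. J. Math.} 51 (1999), 673--744.

\bibitem{BCh} R. F. Bass, Z.-Q. Chen, Stochastic differential equations for Dirichlet processes, \emph{Probab. Theory Related Fields} 121 (2001), 422--446.

\bibitem{BC} L. Beznea, I. C\^impean, Quasimartingales associated to Markov processes, arXiv:1702.06282.

\bibitem{BHT} N. Boull\'e, D. Halikias, A. Townsend, Elliptic PDE learning is provably data-efficient, \emph{Proc. Natl. Acad. Sci. USA} 120 (2023).

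\bibitem{BMN} M. Briane, G. W. Milton, V. Nesi, Change of sign of the corrector's determinant for homogenization in three-dimensional conductivity, \emph{Arch. Ration. Mech. Anal.} 173 (2004), 133--150.

\bibitem{CJ} E. \c Cinlar, J. Jacod, Representation of semimartingale Markov processes in terms of Wiener processes and Poisson random measures, in: \emph{Seminar on Stochastic Processes, 1981}, Birkh\"auser, 159--242.

\bibitem{CJPS} E. \c Cinlar, J. Jacod, P. Protter, M. J. Sharpe, Semimartingales and Markov processes, \emph{Z. Wahrsch. Verw. Gebiete} 54 (1980), 161--219.

\bibitem{CM} T. H. Colding, W. P. Minicozzi II, Harmonic functions on manifolds, \emph{Ann. of Math.} 146 (1997), 725--747.

\bibitem{DMS} K. Dupoiron, P. Mathieu, J. San Mart\'in, Formule d'It\^o pour des diffusions uniform\'ement elliptiques et processus de Dirichlet, arXiv:math/0210118.

\bibitem{EM} S. Eriksson-Bique, M. Murugan, On the energy image density conjecture of Bouleau and Hirsch, preprint, 2025.

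\bibitem{HMT} N. Halko, P.-G. Martinsson, J. A. Tropp, Finding structure with randomness, \emph{SIAM Rev.} 53 (2011), 217--288.

\bibitem{Hi} M. Hino, Upper estimate of martingale dimension for self-similar fractals, \emph{Probab. Theory Related Fields} 156 (2013), 739--793.

\bibitem{HK} B. R. Hunt, V. Yu. Kaloshin, Regularity of embeddings of infinite-dimensional fractal sets into finite-dimensional spaces, \emph{Nonlinearity} 12 (1999), 1263--1275.

\bibitem{JY} J. Jacod, M. Yor, \'Etude des solutions extr\'emales et repr\'esentation int\'egrale des solutions pour certains probl\`emes de martingales, \emph{Z. Wahrsch. Verw. Gebiete} 38 (1977), 83--125.

\bibitem{K} T. Klimsiak, On time-dependent functionals of diffusions corresponding to divergence form operators, arXiv:1003.5484.

\bibitem{Kr} N. V. Krylov, \emph{Controlled Diffusion Processes}, Springer, 1980.

\bibitem{KS} N. V. Krylov, M. V. Safonov, An estimate for the probability of a diffusion process hitting a set of positive measure, \emph{Dokl. Akad. Nauk SSSR} 245 (1979), 18--20.

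\bibitem{Ku} S. Kusuoka, Dirichlet forms on fractals and products of random matrices, \emph{Publ. Res. Inst. Math. Sci.} 25 (1989), 659--680.

\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov, N. N. Ural'ceva, \emph{Linear and Quasilinear Equations of Parabolic Type}, Amer. Math. Soc., 1968.

\bibitem{Li} P. Li, Harmonic sections of polynomial growth, \emph{Math. Res. Lett.} 4 (1997), 35--44.

\bibitem{LZ} T. J. Lyons, W. A. Zheng, On conditional diffusion processes, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 115 (1990), 243--255.

\bibitem{N} N. Nadirashvili, Nonuniqueness in the martingale problem and the Dirichlet problem for uniformly elliptic operators, \emph{Ann. Scuola Norm. Sup. Pisa} 24 (1997), 537--549.

\bibitem{Roz} A. Rozkosz, Backward SDEs and Cauchy problem for semilinear equations in divergence form, \emph{Probab. Theory Related Fields} 125 (2003), 393--407.

\bibitem{SO} F. Sch\"afer, H. Owhadi, Sparse recovery of elliptic solvers from matrix-vector products, \emph{SIAM J. Sci. Comput.} 46 (2024).

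\bibitem{St} D. W. Stroock, Diffusion semigroups corresponding to uniformly elliptic divergence form operators, \emph{S\'eminaire de Probabilit\'es XXII}, Lecture Notes in Math. 1321 (1988), 316--347.

\bibitem{SV} D. W. Stroock, S. R. S. Varadhan, \emph{Multidimensional Diffusion Processes}, Springer, 1979.

\bibitem{Z} A. K. Zvonkin, A transformation of the phase space of a diffusion process that removes the drift, \emph{Math. USSR Sb.} 22 (1974), 129--149.

\end{thebibliography}

\end{document}
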